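\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ep}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\lead}{in}
\DeclareMathOperator{\dist}{dist}

\title{Symplectic classification of strictly convex and strictly concave\\ open toric domains in all dimensions}
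\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a strictly convex or strictly concave toric domain in $\C^n$ is determined, among all star-shaped toric domains and up to permuting the coordinates, by the symplectomorphism type of its interior. The dimension is arbitrary, and no genericity or smoothness is assumed. The proof studies Lagrangian tori close to the boundary. Each circle action has a Morse-Bott torus of chords on such a Lagrangian, and we use cascades to compare the resulting disc counts with continuation maps in Floer homology. A Mayer-Vietoris argument shows that these counts cannot all vanish, and the ratios of their leading terms give the permutation.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\mu:\C^n\to\R^n_{\geq0}$ be the moment map $\mu(z)=(\pi|z_1|^2,\dots,\pi|z_n|^2)$. Let $N$ be a continuous function on $\R^n_{\geq 0}$ which is homogeneous of degree one and positive away from the origin. We call $\Omega=\{N\leq1\}$ a \emph{star-shaped region}, and we write
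\[
\p_+\Omega=\{N=1\},\qquad X_\Omega=\mu^{-1}(\Omega).
\]
The set $X_\Omega$ is a star-shaped toric domain. We say that $\Omega$ is \emph{strictly convex} (resp.\ \emph{strictly concave}) if $N$ is convex (resp.\ concave) and $\p_+\Omega$ contains no line segment. For example, $\{\sum (x_i/a_i)^s\leq1\}$ is strictly convex for $s>1$ and strictly concave for $0<s<1$.

Regions which differ by a permutation of the coordinates give symplectomorphic domains. The classification problem for open toric domains asks to what extent the symplectic manifold $\Int X_\Omega$ determines $\Omega$. The difficulty is that a symplectomorphism of interiors need not extend to the boundary, so it need not conjugate the two Reeb flows. Symplectic homology retains information about the actions of Reeb orbits, but a list of actions does not say where on $\p_+\Omega$ the orbits lie.

We solve the problem whenever one of the two domains is strictly convex or strictly concave. Our main interest is in $n\geq3$.

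\begin{theorem}\label{main}
Let $\Omega,\Omega'\subset\R^n_{\geq0}$ be star-shaped regions, and suppose $\Omega'$ is strictly convex or strictly concave. The following are equivalent.
\begin{enumerate}
\item[(a)] A permutation of the coordinates takes $\Omega$ to $\Omega'$.
\item[(b)] $\Int X_\Omega$ and $\Int X_{\Omega'}$ are symplectomorphic.
\item[(c)] For every $\kappa>1$ there is a compactly supported Hamiltonian diffeomorphism $\psi$ of $\C^n$ with
\[
X_{\kappa^{-1}\Omega'}\subset\psi(X_\Omega)\subset X_{\kappa\Omega'}.
\]
\end{enumerate}
\end{theorem}

Here is the idea. Take a torus $L_p=\mu^{-1}(p)$ in $\p X_\Omega$. Its image $L=\psi(L_p)$ lies in a thin shell around $\p X_{\Omega'}$, but it may be spread over the whole shell. An affine function $f$ with integer slope generates a circle action on $\C^n$, so its time one chords from $L$ to itself form a Morse-Bott family, which is a copy of $L$. We leave this family unperturbed. If $f>0$ on $\mu(L)$, a count of discs then gives a truncated Laurent polynomial $s(f)$, and these satisfy $s(f+f')=s(f)s(f')$.

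The main step is to show that enough of the $s(f)$ are nonzero. By a correspondence with cascades, the vanishing of $s(f)$ forces continuation maps between nondegenerate Floer complexes to vanish. We show that this cannot happen for all members of a family of functions $f$ whose small sublevel sets cover $\mu(L)$. Strict convexity or concavity provides such a family in which the slopes can also be varied in every coordinate direction. The leading term of $s(f)$ then changes by a monomial when the slope changes by a basis vector. The exponents of these monomials form an integer matrix, which does not depend on $p$ and turns out to be the permutation in (a).

\begin{remark}
Condition (c) says that a symplectic Banach-Mazur distance of the kind studied in \cite{Usher} vanishes. Thus the theorem also shows that this distance separates the domains in question.
\end{remark}

\begin{remark}
The hypothesis on $\Omega'$ is used only to know that every point of $\p_+\Omega'$ is an extreme point of the convex hull of $\p_+\Omega'$. We make no claim about pairs of regions which both fail this condition, for instance two polytopes.
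\end{remark}

\subsection{Relations to other work}

The holomorphic version of the problem, the classification of bounded Reinhardt domains, was solved by Sunada \cite{Sunada}. In symplectic geometry, rigidity of torus invariant domains in $T^*\mathbb{T}^n$ goes back to Benci and Sikorav \cite{Sikorav}. Their argument uses the first homology of the domain, which vanishes for $X_\Omega$.

Floer, Hofer and Wysocki \cite{FHW} classified open ellipsoids and open polydisks. The result closest to ours is due to Hutchings \cite{Hclass}, who used barcodes of equivariant symplectic homology to classify generic open convex or concave toric domains in $\R^4$. Other invariants of open domains are constructed in \cite{CFHW}, \cite{Hzeta}, \cite{BG}, and the last two papers use them to distinguish toric domains from nontoric ones. For $n\geq3$ we know of no earlier classification of an infinite dimensional family of open toric domains containing the origin. Note that in these dimensions a single torus does not remember its position: by Chekanov \cite{Ch96}, $L_p$ and $L_q$ are often Hamiltonian isotopic when $q$ is not a permutation of $p$.

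One step of our argument resembles the approach of Yao \cite{Yao}. There one counts curves in a symmetric Morse-Bott situation, and identifies the counts of a nondegenerate problem with counts of cascades, that is, curves joined by gradient trajectories in the families of orbits. Cascades were introduced in \cite{Bourgeois} and \cite{Frauenfelder}; see also \cite{BO}. We use cascades for chords of circle actions in Proposition \ref{cascade}. We do not need Yao's gluing theorem itself. In our setting the correspondence is only required up to chain homotopy, and gluing at a boundary node as in \cite{BC} suffices.

Several other ingredients are borrowed. The elements $s(f)$ are truncations of the Lagrangian version \cite{AS}, \cite{HLL} of the Seidel representation \cite{Se97}. Floer theory below the smallest area of a disc is due to Chekanov \cite{Ch98}; see also \cite{Oh}. Lemma \ref{MV} and its proof adapt Varolgunes's Mayer-Vietoris argument \cite{Varolgunes} to Lagrangians. The use of a fine cover of the moment image is modelled on Entov and Polterovich \cite{EP}, and the interpretation of disc counts as functions on a mirror torus comes from family Floer theory \cite{Abouzaid}. The new steps are Propositions \ref{unity} and \ref{matrix}.

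\subsection{Application to symplectic isotopies}

The permutation we construct is locally constant in families. This has the following consequence, which fails for the round ball.

\begin{theorem}\label{isotopy}
Let $\Omega$ be strictly convex or strictly concave. A nontrivial permutation of the coordinates which preserves $\Omega$ is not smoothly isotopic to the identity through symplectomorphisms of $\Int X_\Omega$.
\end{theorem}

\subsection{Outline}

Section \ref{setup} introduces the equations and states the standard analytic facts we use. In Section \ref{discs} we define $s(f)$. Section \ref{floer} relates it to continuation maps by means of cascades, and Section \ref{partition} proves the nonvanishing result. In Section \ref{algebra} we extract the integer matrix. The two theorems are proved in Section \ref{proofs}.

\section{Setup and transversality}\label{setup}

In this section we describe a class of Cauchy-Riemann equations which contains all those we need.

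\begin{convention}
We use $\lambda=\frac12\sum(x_j\,dy_j-y_j\,dx_j)$, $\omega=d\lambda$, and $\omega(X_H,\cdot)=dH$. The torus $\mathbb{T}^n=\R^n/\Z^n$ acts by $\theta\cdot z=(e^{2\pi i\theta_j}z_j)_j$. Functions on $\R^n$ are regarded as Hamiltonians by composing with $\mu$. They Poisson commute, and their flows preserve $\mu$. We let $\cV$ be the space of smooth functions on $\R^n$ which are constant outside a compact set, and
\[
\cA=\{a-\la v,\cdot\ra : a\in\R,\ v\in\Z^n\}.
\]
The flow of $a-\la v,\cdot\ra$ is $z\mapsto (tv)\cdot z$. For $v\in\Z^n$ we write $\deg v=\sum v_i$. Norms and distances in $\R^n$ refer to the maximum norm.
\end{convention}

Fix $\ep>0$, a point $p\in(\ep,\infty)^n$, and a compactly supported Hamiltonian diffeomorphism $\psi$. Put
\[
L=\psi(L_p),\qquad J_0=\psi_*i .
\]
We identify $H_1(L)=H_1(L_p)=\Z^n$. The class $\alpha$ has $\lambda$-period $\la\alpha,p\ra$ and Maslov index $2\deg\alpha$. A nonconstant holomorphic disc with boundary on $L_p$ has a nonconstant coordinate, and hence area at least $\min p_i$. Therefore
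\begin{equation}\label{threshold}
\text{every nonconstant $J_0$-holomorphic disc with boundary on $L$ has area greater than $\ep$.}
\end{equation}
It is essential that this bound does not depend on $\psi$.

Our counts take values in the ring $\cR$ of finite sums of monomials $T^cY^\alpha$, with $c\geq0$, $\alpha\in\Z^n$ and coefficients in $\F$, modulo the ideal $(T^\ep)$.

Let $\Sigma$ be the closed disc or the strip $\R\times[0,1]$ with coordinates $(s,t)$. Let $\p_0\Sigma$ be the boundary of the disc in the first case and $\R\times\{0\}$ in the second. For strips we also use an auxiliary Lagrangian $L'=\chi(L)$, where $\chi$ is a compactly supported Hamiltonian diffeomorphism. We fix a smooth nondecreasing function $\tau(t)$ equal to $0$ near $t=0$ and to $1$ near $t=1$. A \emph{chord} of $b\in\cV$ is a solution of $\dot x=\tau'(t)X_b(x)$ with $x(0)\in L$ and $x(1)\in L'$. Along a chord, $\mu$ is a constant lying in $\mu(L)$.

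\begin{definition}
A \textbf{datum} on $\Sigma$ is a triple $\cD=(K,\theta,J)$ as follows.
\begin{enumerate}
\item $K$ is a one-form on $\Sigma$ with values in a finite dimensional subspace of $\cV$. Its curvature $dK$, divided by an area form, is a nonnegative function on $\Sigma\times\C^n$.
\item $\theta$ is a map $\p_0\Sigma\to\mathbb{T}^n$. There is a real one-form $\eta$ on $\p_0\Sigma$ such that $K|_{\p_0\Sigma}=\eta-\la d\theta,\cdot\ra$ on a neighborhood of $\mu(L)$.
\item $J$ is a family of compatible almost complex structures parametrized by $\Sigma$, standard outside a compact subset of $\C^n$, with $J_\zeta=\theta(\zeta)_*J_0$ for $\zeta\in\p_0\Sigma$.
\item If $\Sigma$ is the strip, then $K$ restricts to zero and $J=\chi_*J_0$ along $\R\times\{1\}$. For $\pm s$ large we have $\theta=0$ and $K=b_\pm\,d\tau$, where $b_\pm\in\cV$ has nondegenerate chords, and $J$ is independent of $s$ and regular for the Floer equation of $b_\pm$.
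\end{enumerate}
The \textbf{type} of $\cD$ is the function $\int\eta-\la\int d\theta,\cdot\ra\in\cA$. We call $\cD$ \textbf{positive} if its curvature is strictly positive on $\{\zeta\}\times\C^n$ for some $\zeta$.
\end{definition}

A \emph{solution} for $\cD$ is a map $u:\Sigma\to\C^n$ with
\[
(du-X_K(u))^{0,1}=0,\qquad u(\zeta)\in\theta(\zeta)\cdot L\quad\text{for }\zeta\in\p_0\Sigma .
\]
On the strip we also require $u(\R\times\{1\})\subset L'$ and convergence to chords of $b_\pm$. Since the values of $K$ Poisson commute, the energy identity reads
\begin{equation}\label{energy}
E(u):=\int_\Sigma\big(u^*\omega+d(K(u))\big)=\frac12\int_\Sigma|du-X_K|^2+\int_\Sigma(dK)(u).
\end{equation}
Both terms on the right are nonnegative.

Let $\gamma=\theta^{-1}\cdot u|_{\p_0\Sigma}$, a path or loop in $L$. Along $\p_0\Sigma$ we have $u^*\lambda=\gamma^*\lambda+\la d\theta,\mu(u)\ra$. So when $E(u)$ is computed by Stokes' theorem, $\p_0\Sigma$ contributes
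\begin{equation}\label{stokes}
\int\gamma^*\lambda+\int\eta .
\end{equation}
In particular $E$ is locally constant in families of solutions, also when the datum varies with fixed type and fixed ends.

For a disc put $[\p u]=[\gamma]\in\Z^n$. For a strip let $[\p u]$ be the sum of the classes of $\gamma$ and of the reversed path $\chi^{-1}u(\cdot,1)$, where paths in $L$ are closed up using fixed paths to a base point. The \emph{weight} of $u$ is $T^{E(u)}Y^{-[\p u]}\in\cR$. Weights multiply under gluing, and only solutions with $E(u)<\ep$ contribute.

\begin{lemma}\label{compact}
Spaces of solutions with $E\leq\ep$ are compact up to breaking of strips. The same holds for compact families of data.
\end{lemma}
\begin{proof}
Outside a large ball $X_K=0$ and $J$ is standard, so the maximum principle gives a $C^0$ bound. By \eqref{energy}, Gromov compactness applies and a bubble has area at most $\ep$. There are no nonconstant spheres in $\C^n$. After applying $\theta(\zeta)^{-1}$ or $\chi^{-1}$, a disc bubble would contradict \eqref{threshold}.
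\end{proof}

\begin{convention}[Transversality]\label{trans}
We allow two kinds of perturbation of a datum. We may vary $J$ over a compact part of the interior of $\Sigma$. We may also add to $K$ a small Hamiltonian term, not necessarily a function of $\mu$, with compact support in the open subset of $\Int\Sigma\times\C^n$ where the curvature is strictly positive. The curvature then acquires a Poisson bracket term but stays nonnegative, so the preceding discussion still applies.

If $E(u)>0$, then by \eqref{energy} either $du\neq X_K$ on an open set, or the graph of $u$ meets the region where $K$ may be varied. In either case the usual argument \cite[Section 8.3]{MS}, \cite[Section 9]{Se08} applies. Thus for generic perturbations all solutions with $E>0$ are regular, also in one-parameter families. A positive datum has no solutions with $E=0$. For the other data we use, these solutions are examined in Section \ref{floer}.
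\end{convention}

Besides the gluing of broken Floer strips and broken gradient trajectories, we use gluing at a boundary node; see \cite[Section 4]{BC} and \cite[Chapter 7]{FOOO}. We call a datum \emph{trivial} near a point of $\p_0\Sigma$ if $K=0$, $\theta=0$ and $J=J_0$ there. Let $\cD$ be a datum on the disc, trivial near $1$, and let $\cD'$ be a datum on $\Sigma$, trivial near $\zeta_0\in\p_0\Sigma$. Identify the complement of $1$ in the disc with the upper half plane, scale $\cD$ by a small number $r>0$, and insert it into $\cD'$ at $\zeta_0$. This gives a datum $\cD\#_r\cD'$ on $\Sigma$ whose type is the sum of the two types.

As $r\to0$, solutions for $\cD\#_r\cD'$ with $E<\ep$ converge, up to subsequences and breaking of strips, to pairs $(u,u')$ of solutions for $\cD$ and $\cD'$ with $u(1)=u'(\zeta_0)$. No further disc can appear, by \eqref{threshold}. The gluing theorem is the converse: if such a pair is transversely cut out and rigid, possibly after imposing incidence conditions at other marked points, then it is the limit of exactly one end of the corresponding moduli space parametrized by $r$.

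\section{Counting discs on a Morse-Bott torus}\label{discs}

In this section we define the disc counts. Let $\cA_+$ be the set of $f\in\cA$ which are strictly positive on $\mu(L)$. A \emph{positive extension} of $f\in\cA_+$ is a function $\tilde f\in\cV$ which is positive everywhere and equals $f$ near $\mu(L)$.

Let $f=a-\la v,\cdot\ra\in\cA_+$. Choose a one-form $\beta$ on the disc which vanishes near $1$ and satisfies $d\beta\geq0$ and $\int d\beta=1$. Then $K=\tilde f\beta$ and $\theta(\zeta)=v\int_1^\zeta\beta$, with a suitable $J$, form a positive datum of type $f$ which is trivial near $1$.

For any positive datum of type $f$ on the disc, generically perturbed, let $\mathcal{M}_\alpha$ be the space of solutions with $[\p u]=-\alpha$. By \eqref{stokes} and the Riemann-Roch formula,
\begin{equation}\label{dimension}
E(u)=a-\la\alpha,p\ra,\qquad \dim\mathcal{M}_\alpha=n+2\deg v-2\deg\alpha .
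\end{equation}
When this energy is less than $\ep$, the space $\mathcal{M}_\alpha$ is a closed manifold, and it is nonempty for only finitely many such $\alpha$. Using $ev(u)=\theta(1)^{-1}\cdot u(1)$ we define
\[
\sigma(f)=\sum_\alpha ev_*[\mathcal{M}_\alpha]\;T^{a-\la\alpha,p\ra}Y^\alpha\in H_*(L;\F)\otimes\cR .
\]
In a Morse complex of $L$, this class is represented by the count of discs followed by a semi-infinite gradient trajectory. We write
\[
s(f)=\sum_\alpha n_\alpha(f)\,T^{a-\la\alpha,p\ra}Y^\alpha\in\cR
\]
for the coefficient of the fundamental class $[L]$ in $\sigma(f)$.

\begin{proposition}\label{seidel}
The class $\sigma(f)$ does not depend on the datum, and has the following properties.
\begin{enumerate}
\item $\sigma(f+c)=T^c\sigma(f)$ for every constant $c\geq0$.
\item $\sigma(f+f')=\sigma(f)\sigma(f')$ for the intersection product. Hence $s(f+f')=s(f)s(f')$.
\item If $n_\alpha(f)\neq0$, then $\deg\alpha=\deg v$.
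\item Let $(\psi,p)$ vary in a smooth compact finite dimensional family, with $p\in(\ep,\infty)^n$ and $f>0$ on $\mu(L)$ throughout. Only finitely many $\alpha$ occur in $s(f)$ over the whole family. The number $n_\alpha(f)$ is constant along any path on which $a-\la\alpha,p\ra<\ep$.
\end{enumerate}
\end{proposition}
\begin{proof}
Two positive data of the same type are joined by interpolating linearly between the forms $K$ and between lifts of the maps $\theta$ to $\R^n$. The conditions on $K$ and $\theta$ are convex, and $J$ can be extended from its prescribed boundary values. A generic perturbation of this path gives a cobordism between the spaces $\mathcal{M}_\alpha$, which is compact by Lemma \ref{compact}. This proves independence of the datum.

Adding $c\beta$ to $K$ does not change the equation, which gives (1). For (2), take data $\cD,\cD'$ of types $f,f'$ and compute $\sigma(f+f')$ from $\cD\#_r\cD'$, evaluating at a boundary point different from the node. Letting $r\to0$ shows that this class is represented by the fiber product over $L$ of the two moduli spaces. Moving the evaluation point to the node is a homotopy of the evaluation map, so the class is the intersection product. Property (3) follows from \eqref{dimension}.

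For (4), choose a single $\tilde f$ equal to $f$ near all the sets $\mu(L)$. Since \eqref{threshold} holds for every member of the family, so does the proof of Lemma \ref{compact}, uniformly. This gives the finiteness. Along a path as in the statement, the parametrized space $\mathcal{M}_\alpha$ is a compact cobordism.
\end{proof}

\section{Continuation maps and cascades}\label{floer}

In this section we compare $\sigma(f)$ with maps between nondegenerate Floer complexes. Fix $\delta>0$ and a quotient ring $R$ of $\cR$.

\begin{convention}\label{aux}
We will use functions $b$ in a subgroup of $\cV$ generated by the constants and finitely many other functions, chosen before $\chi$. By Sard's theorem we can take $\chi$ to be a cut off translation, of Hofer norm less than $\delta$, such that all these functions have nondegenerate chords.
\end{convention}

Let $C(b)$ be the free $R$-module on the chords of $b$. Its differential counts index one solutions for $K=b\,d\tau$ modulo translation, with their weights. We always read strips from $s=-\infty$ to $s=+\infty$. By Lemma \ref{compact} this is a complex, and we denote its homology by $H(b)$. We use the same $J$ for functions which differ by a constant $c$, so that $H(b+c)=H(b)$.

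We need one standard fact about these groups, the comparison with Morse homology below the bubbling threshold \cite{Ch98}, \cite{Oh}. Since $\chi$ has Hofer norm less than $\delta$, there are $R$-linear maps
\begin{equation}\label{PSS}
H_*(L;\F)\otimes R\longrightarrow H(0)\longrightarrow H_*(L;\F)\otimes R
\end{equation}
whose composition is multiplication by $T^\delta$. Recall the reason. The maps count half-strips whose boundary condition, together with $J_0$, follows the isotopy from $L$ to $L'$. Their composition is homotopic to $T^\delta$ times a count of $J_0$-holomorphic discs on $L$ with two marked points. By \eqref{threshold} only constant discs contribute, and these have weight $1$, so the variables $Y^\alpha$ do not affect the argument.

We call $g\in\cV$ \emph{admissible} if $g\geq0$ and $g$ vanishes to infinite order at each of its zeros. Positive functions are admissible, as are sums of admissible functions. If $h\in\cV$ is nonnegative, then $e^{-1/h}$ is admissible and has the same zeros as $h$.

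Fix a smooth nondecreasing function $\rho(s)$ equal to $0$ for $s\leq0$ and to $1$ for $s\geq1$. For admissible $g$, consider the datum of type $0$ given by
\begin{equation}\label{cont}
K=(b+\rho(s)g)\,d\tau,\qquad\theta=0 .
\end{equation}
By \eqref{energy}, its solutions with $E=0$ are exactly the $s$-independent strips over chords $x$ of $b$ with $g(\mu(x))=0$. Since $g$ vanishes to infinite order there, the linearized operator is that of a trivial Floer strip, apart from a possible dependence of $J$ on $s$. It has index zero, and it has no kernel by the linearized energy identity. So these solutions are regular. With Convention \ref{trans} we obtain a continuation map
\[
\iota_g:C(b)\longrightarrow C(b+g).
\]
Its part of energy zero sends $x$ to $x$ if $g(\mu(x))=0$, and to $0$ otherwise.

On homology we have, by the usual homotopies,
\[
\iota_g\iota_{g'}=\iota_{g+g'},\qquad \iota_c=T^c\quad\text{for constants }c\geq0 .
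\]
In these homotopies the solutions of energy zero are again the $s$-independent strips over common zeros of $g$ and $g'$, so they are regular.

We now come to the correspondence with cascades.

\begin{proposition}\label{cascade}
Let $\tilde f$ be a positive extension of $f\in\cA_+$. If $\sigma(f)$ vanishes in $H_*(L;\F)\otimes R$, then $\iota_{\tilde f+\delta}$ vanishes on $H(b)$ for every $b$.
\end{proposition}
\begin{proof}
\textbf{Step 1.} We split off a disc from the continuation datum. Write $f=a-\la v,\cdot\ra$, and define a datum $\cD'$ on the strip by
\[
K=(b+\delta\rho(s))\,d\tau+\tilde f\,d\big((\tau-1)\rho\big),\qquad\theta(s)=-\rho(s)v .
\]
Its curvature is $\delta\rho'\tau'\,ds\wedge dt$, so it is positive. The form $K$ restricts to $0$ on $\R\times\{1\}$ and to $-\tilde f\rho'\,ds$ on $\R\times\{0\}$. Hence $\cD'$ has type $-f$, and its ends are $b$ and $b+\tilde f+\delta$. We choose $J$ so that $\cD'$ is trivial near $\zeta_0=(-1,0)$.

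Let $\cD$ be the disc datum of type $f$ from Section \ref{discs}. Then $\cD\#_r\cD'$ is positive, and has the same type and ends as the datum \eqref{cont} with $g=\tilde f+\delta$. Linear interpolation, as in Proposition \ref{seidel}, shows that the two data define chain homotopic maps. Letting $r\to0$, we find that $\iota_{\tilde f+\delta}$ is chain homotopic to the map which counts rigid pairs $(u,u')$ of solutions for $\cD$ and $\cD'$ with $u(1)=u'(\zeta_0)$.

\textbf{Step 2.} Choose a generic Morse function and metric on $L$, with downward gradient flow $\phi^\ell$ and Morse complex $CM$ over $R$. A \emph{cascade} is a triple $(u,\ell,u')$, where $u$ and $u'$ are solutions for $\cD$ and $\cD'$, $\ell\geq0$, and
\[
\phi^\ell(u(1))=u'(\zeta_0).
\]
Consider the one dimensional spaces of cascades of total energy less than $\ep$. By Lemma \ref{compact}, their boundary consists of the pairs from Step 1 at $\ell=0$, cascades with a broken Floer strip, and cascades whose gradient trajectory breaks at $\ell=\infty$. Thus the count of rigid cascades is a chain homotopy from the map of Step 1 to
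\[
x\longmapsto m(\hat\sigma\otimes x).
\]
Here $\hat\sigma\in CM$ is the cycle representing $\sigma(f)$, and $m:CM\otimes_R C(b)\to C(b+\tilde f+\delta)$ is the chain map which counts solutions $u'$ with $u'(\zeta_0)$ on the unstable manifold of a given critical point. By hypothesis $\hat\sigma$ is a boundary, so this map is zero on homology.
\end{proof}

The second property we need concerns functions with disjoint supports. The argument follows \cite{Varolgunes}.

\begin{lemma}\label{MV}
Let $g,g'$ be admissible with $gg'=0$. On homology, the following hold.
\begin{enumerate}
\item If $y\in H(b+g')$ and $\iota_gy=0$, then $y=\iota_{g'}y'$ for some $y'\in H(b)$ with $\iota_gy'=0$.
\item $\ker\iota_{g+g'}=\ker\iota_g+\ker\iota_{g'}$ in $H(b)$.
\item If $g$ vanishes near $\mu(L)$, then $\iota_g$ is an isomorphism.
\end{enumerate}
\end{lemma}
\begin{proof}
The family $K_r=(b+\rho(s-r)g+\rho(s+r)g')\,d\tau$, $r\in\R$, gives a chain homotopy between $\iota_g\iota_{g'}$ and $\iota_{g'}\iota_g$. The differentials, the four continuation maps and this homotopy define a differential on
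\[
Q=C(b)\oplus C(b+g)\oplus C(b+g')\oplus C(b+g+g').
\]
We claim that $Q$ is acyclic. Only finitely many solutions are counted. Choose $e>0$ smaller than all their nonzero energies, and reduce modulo $T^e$. The Floer differentials vanish. So does the homotopy, because its solutions of energy zero exist for all $r$ and are not rigid. Only the energy zero parts of the continuation maps remain.

Hence $Q/T^eQ$ splits into three summands, according to whether a chord lies over $\{g>0\}$, over $\{g'>0\}$, or over $\{g=g'=0\}$. On the first summand the two maps $\iota_g$ vanish and the two maps $\iota_{g'}$ are bijections on generators. On the second the roles are reversed. On the third all four maps are the identity. Each summand is contractible. Now $T^e$ is nilpotent and $Q$ is free, so the filtration of $Q$ by powers of $T^e$ is finite and has contractible quotients. This proves the claim.

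For (1), represent $y$ by a cycle $\hat y$ and choose $w$ with $\p w=\iota_g\hat y$. Then $(0,0,\hat y,w)$ is a cycle in $Q$. The first component of a primitive is a cycle in $C(b)$, and its class $y'$ has the required properties.

For (2), suppose $\iota_g\iota_{g'}y=0$. By (1) there is $y'\in\ker\iota_g$ with $\iota_{g'}y'=\iota_{g'}y$, and then $y-y'\in\ker\iota_{g'}$. The other inclusion is clear.

For (3), recall that all chords lie over $\mu(L)$. So $b$ and $b+g$ have the same chords, and $\iota_g$ is the identity modulo a nilpotent ideal.
\end{proof}

\section{A partition of unity}\label{partition}

We can now show that the disc counts do not all vanish. Put $C_n=(n+1)(n+2)+1$. It will matter that this constant does not depend on the number of functions in the next statement.

\begin{proposition}\label{unity}
Let $\cF\subset\cA_+$ be a finite set such that the half spaces $\{f<\delta\}$, $f\in\cF$, cover $\mu(L)$. Then $T^{C_n\delta}$ belongs to the ideal of $\cR$ generated by the elements $s(f)$, $f\in\cF$.
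\end{proposition}
\begin{proof}
Let $R$ be the quotient of $\cR$ by this ideal. We must show that $T^{C_n\delta}=0$ in $R$.

\textbf{Step 1.} For $f\in\cF$, the image of $\sigma(f)$ lies in $H_{<n}(L;\F)\otimes R$. So over $R$ we have
\[
\sigma((n+1)f)=\sigma(f)^{n+1}=0.
\]
Let $F_f$ be a positive extension of $(n+1)f$. By Proposition \ref{cascade},
\begin{equation}\label{vanish}
\iota_{F_f+\delta}=0\quad\text{on every }H(b).
\end{equation}
Put $c=(n+2)\delta$. The open sets $O_f=\{F_f+\delta<c\}$ cover $\mu(L)$.

\textbf{Step 2.} Let $g$ be admissible with compact support in some $O_f$. We claim that $T^c$ annihilates $\ker\iota_g$ in every $H(b)$.

Choose an admissible $g'$ which vanishes near the support of $g$ and satisfies $g'+c>F_f+\delta$ everywhere. This is possible because $F_f$ is bounded and $c>F_f+\delta$ on $O_f$. If $\iota_gy=0$, then $y=\iota_{g'}y'$ by Lemma \ref{MV}(1). Using \eqref{vanish} we get
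\[
T^cy=\iota_{g'+c}\,y'=\iota_{g'+c-F_f-\delta}\;\iota_{F_f+\delta}\,y'=0 .
\]

\textbf{Step 3.} Take a fine triangulation of $\R^n$ and consider the open stars of the vertices of its barycentric subdivision. Give such a star the color $k\in\{0,\dots,n\}$ if its center is the barycenter of a $k$-simplex. Distinct stars of the same color are disjoint. Finitely many stars meet $\mu(L)$, and if the triangulation is fine enough each of these lies in some $O_f$.

Choose an admissible function with compact support in each of these stars, so that the sum of all the functions exceeds $\ep$ on $\mu(L)$. Let $g_k$ be the sum of those of color $k$. We have now specified finitely many functions, including the functions $g'$ of Step 2, and we choose $\chi$ as in Convention \ref{aux}. By Step 2 and repeated use of Lemma \ref{MV}(2), $T^c$ annihilates $\ker\iota_{g_k}$ in every $H(b)$. It follows that $T^{(n+1)c}$ annihilates the kernel of the composition
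\[
\iota_G=\iota_{g_0}\cdots\iota_{g_n},\qquad G=g_0+\dots+g_n .
\]

\textbf{Step 4.} Choose an admissible $g_\infty$ which vanishes near $\mu(L)$ and satisfies $G+g_\infty>\ep$ everywhere, and include it among the functions of Convention \ref{aux}. Then
\[
\iota_{g_\infty}\iota_G=T^\ep\,\iota_{G+g_\infty-\ep}=0 .
\]
By Lemma \ref{MV}(3) we conclude that $\iota_G=0$. So $T^{(n+1)c}$ annihilates all of $H(0)$. By \eqref{PSS}, the element $T^{(n+1)c+\delta}=T^{C_n\delta}$ annihilates $H_*(L;\F)\otimes R$, and hence is zero in $R$.
\end{proof}

\section{From disc counts to an integer matrix}\label{algebra}

In this section $S\subset\R^n$ is a compact set such that every point of $S$ is an extreme point of the convex hull of $S$. We study tori $L$ with $\mu(L)$ close to $S$. The assumption on $S$ enters only through the following lemma.

\begin{lemma}\label{peak}
For every $q\in S$ and $\delta>0$ there is $f\in\cA$ with $f(q)<\delta$ and $f(x)>\|x-q\|$ for all $x\in S$.
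\end{lemma}
\begin{proof}
Let $W\subset\R^{n+1}$ be the convex hull of the compact set $\{(x,(n+1)\|x-q\|):x\in S\}$. Since $q$ is extreme, the only point of $W$ over $q$ is $(q,0)$. Take a hyperplane which strictly separates $(q,\delta)$ from $W$. It is not vertical, so it is the graph of an affine function $\ell$ with $\ell(q)<\delta$ and $\ell(x)>(n+1)\|x-q\|$ on $S$. Round the slope of $\ell$ to an integer vector, keeping the value at $q$. This changes $\ell(x)$ by at most $n\|x-q\|$.
\end{proof}

\begin{proposition}\label{matrix}
Let $\ep>0$ and $0<c<\ep/10$. There is an open neighborhood $U$ of $S$ with the following property. To each pair $(\psi,p)$ with $p\in(\ep,\infty)^n$ and $\mu(\psi(L_p))\subset U$ one can assign an integer $n\times n$ matrix $A=A(\psi,p)$ such that:
\begin{enumerate}
\item each row of $A$ has sum $1$;
\item $\dist(Ap,S)\leq c$ and $\dist(Ap,\mu(\psi(L_p)))\leq2c$;
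\item $A$ is locally constant in smooth finite dimensional families of pairs $(\psi,p)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $\delta=c/C_n$. By Lemma \ref{peak} and compactness there are a finite set $\cF\subset\cA$ and points $q^f\in S$, $f\in\cF$, such that $S$ is contained in the open set
\[
U=\{x: f(x)>\|x-q^f\|\text{ for all }f\in\cF,\text{ and }f(x)<\delta\text{ for some }f\in\cF\}.
\]
Suppose $L=\psi(L_p)$ has $\mu(L)\subset U$. Fix $i\in\{1,\dots,n\}$, and for $f\in\cF$ define
\[
f^\pm(x)=f(x)\mp(x_i-q^f_i).
\]
The functions $f$ and $f^\pm$ belong to $\cA_+$, and by Proposition \ref{seidel},
\begin{equation}\label{square}
s(f^+)s(f^-)=s(f)^2 .
\end{equation}

For nonzero $y\in\cR$, let $\nu(y)\in[0,\ep)$ be the smallest exponent of $T$ in $y$, and let $\lead(y)\in\F[\Z^n]$ be its coefficient. Put $\nu(0)=\infty$. The Laurent polynomial ring $\F[\Z^n]$ is an integral domain. Hence $yy'\neq0$ if and only if $\nu(y)+\nu(y')<\ep$, and in that case
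\[
\nu(yy')=\nu(y)+\nu(y'),\qquad\lead(yy')=\lead(y)\lead(y').
\]
We abbreviate $\nu(s(f))$ to $\nu(f)$ and $\lead(s(f))$ to $\lead(f)$.

\textbf{Step 1.} Call $f\in\cF$ \emph{active} if $\nu(f)<\ep/10$. For active $f$, equation \eqref{square} gives
\begin{equation}\label{pm}
\nu(f^+)+\nu(f^-)=2\nu(f)<\ep/5,\qquad\lead(f^+)\lead(f^-)=\lead(f)^2 .
\end{equation}
By Proposition \ref{unity} we can write $T^c=\sum_{f\in\cF}y_f\,s(f)$ with $y_f\in\cR$. In particular some $f$ has $\nu(f)\leq c$, and this $f$ is active. The inactive terms add up to $T^cy$ with $\nu(y)>0$, and $1-y$ is a unit since $y$ is nilpotent. So $T^c$ lies in the ideal generated by the $s(f)$ with $f$ active.

\textbf{Step 2.} Let $f$ and $g$ be active. The functions $f^++g$ and $f+g^+$ differ by a constant. So one of the two products $s(f^+)s(g)$ and $s(f)s(g^+)$ is $T^d$ times the other, for some $d\geq0$. Both products have $\nu<3\ep/10$ by \eqref{pm}, so $d<3\ep/10$. It follows that
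\begin{equation}\label{cross}
\frac{\lead(f^+)}{\lead(f)}=\frac{\lead(g^+)}{\lead(g)},\qquad T^{3\ep/10}s(f^+)s(g)\in s(f)\cR .
\end{equation}
Let $r_i$ denote this common ratio, which so far is only a rational function.

\textbf{Step 3.} We show that $r_i$ is a monomial. Fix an active $f$. The second statement in \eqref{cross} holds for all active $g$, so Step 1 gives
\[
T^{3\ep/10+c}s(f^+)\in s(f)\cR .
\]
The left side has $\nu<6\ep/10$, so it is nonzero. Taking leading coefficients, we see that $\lead(f)$ divides $\lead(f^+)$ in $\F[\Z^n]$. By the same argument it divides $\lead(f^-)$. By \eqref{pm} the product of the two quotients is $1$. The units of $\F[\Z^n]$ are the monomials, and therefore
\begin{equation}\label{monomial}
\lead(f^+)=Y^{a_i}\lead(f)\qquad\text{for some }a_i\in\Z^n\text{ and all active }f.
\end{equation}
We define $A$ to be the matrix with rows $a_1,\dots,a_n$.

\textbf{Step 4.} We prove (1) and (2). Take $f=a-\la v,\cdot\ra\in\cF$ with $\nu(f)\leq c$, and write $q=q^f$. Then $f^+=a+q_i-\la v+e_i,\cdot\ra$. If $Y^\alpha$ occurs in $\lead(f)$, then $Y^{\alpha+a_i}$ occurs in $\lead(f^+)$. By Proposition \ref{seidel}(3) we get $\deg a_i=1$. Comparing exponents of $T$ gives
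\[
\nu(f^+)-\nu(f)=q_i-\la a_i,p\ra .
\]
Since $0\leq\nu(f^+)\leq2\nu(f)$, the left side has absolute value at most $c$. Thus $\|Ap-q\|\leq c$.

If $0\leq c'<\min_{\mu(L)}f$, then $s(f)=T^{c'}s(f-c')$, so $c'\leq\nu(f)$. Hence some $x\in\mu(L)$ has $f(x)\leq c$. By the definition of $U$ this point satisfies $\|x-q\|<c$, and so $\|Ap-x\|\leq2c$.

\textbf{Step 5.} We prove (3). Let $f$ be active at $(\psi_0,p_0)$, and consider a compact neighborhood of this pair in the family. By Proposition \ref{seidel}(4), only finitely many classes $\alpha$ occur in $s(f)$ or $s(f^+)$ over this neighborhood. After shrinking it, the coefficient of each of these classes which has energy less than $\ep/2$ at $p_0$ is constant, and the remaining classes have energy greater than $\ep/3$ throughout.

Hence for $(\psi,p)$ close to $(\psi_0,p_0)$ the function $f$ is still active, and the new $\lead(f)$ is the sum of those monomials $Y^\alpha$ of the old $\lead(f)$ which maximize $\la\alpha,p\ra$. The same holds for $f^+$. This operation commutes with multiplication by $Y^{a_i}$, so \eqref{monomial} persists with the same $a_i$.
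\end{proof}

\section{Proofs of the theorems}\label{proofs}

We first check that Section \ref{algebra} applies to $S=\p_+\Omega'$ when $\Omega'=\{N\leq1\}$ is strictly convex or strictly concave. Suppose a point of $S$ is a convex combination, with positive coefficients, of at least two distinct points of $S$. Then equality holds in Jensen's inequality for $N$, so $N=1$ on the convex hull of these points. Thus $S$ contains a segment, which is a contradiction.

\begin{proof}[Proof of Theorem \ref{main}]
Clearly (a) implies (b).

\textbf{Step 1.} We show that (b) implies (c). Let $\varphi:\Int X_\Omega\to\Int X_{\Omega'}$ be a symplectomorphism. Given $\kappa>1$, choose $r\in(\kappa^{-1},1)$ so that $X_{r\Omega}$ contains the compact set $\varphi^{-1}(X_{\kappa^{-1}\Omega'})$. By the extension after restriction principle (see \cite{Schlenk}), a symplectic embedding of a star-shaped open set into $\C^n$ agrees on any compact subset with a compactly supported Hamiltonian diffeomorphism. Let $\psi_0$ be such a diffeomorphism which equals $\varphi$ on $X_{r\Omega}$. Then $\psi(z)=r^{-1/2}\psi_0(r^{1/2}z)$ satisfies (c).

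\textbf{Step 2.} Assume (c), and put $S=\p_+\Omega'$. For integers $k>n$ let
\[
P_k=\Big\{p\in\p_+\Omega: p_i\geq\tfrac1k\textstyle\sum_jp_j\text{ for all }i\Big\}.
\]
Radial projection identifies $P_k$ with a simplex, so $P_k$ is compact and connected. Choose $\ep_k>0$ with $P_k\subset(\ep_k,\infty)^n$, and choose $0<c_k<\min(\ep_k/10,1/k)$. Let $U_k$ be the neighborhood of $S$ given by Proposition \ref{matrix} for these constants.

If $\psi$ is as in (c), then $\psi(\p X_\Omega)$ lies in $X_{\kappa\Omega'}\setminus\Int X_{\kappa^{-1}\Omega'}$. Taking $\kappa$ close to $1$, we obtain $\psi_k$ with $\mu(\psi_k(L_p))\subset U_k$ for all $p\in P_k$. The matrix $A(\psi_k,p)$ is defined and locally constant for $p$ in an open neighborhood of $P_k$ in $\R^n$. So it has a constant value $A_k$ on $P_k$, and
\begin{equation}\label{close}
\dist(A_kp,S)<1/k\qquad\text{for all }p\in P_k .
\end{equation}

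\textbf{Step 3.} The sets $P_k$ increase with $k$, and $P_{n+1}$ contains a basis of $\R^n$. By \eqref{close} the integer matrices $A_k$ are therefore bounded, and infinitely many of them equal the same matrix $A$. Since the union of the $P_k$ is dense in $\p_+\Omega$, we conclude that
\[
A(\p_+\Omega)\subset\p_+\Omega' .
\]
The set $\p_+\Omega$ contains a positive multiple of each basis vector $e_j$, while $\p_+\Omega'\subset\R^n_{\geq0}\setminus\{0\}$. So $A$ has nonnegative entries and no zero column. Its rows are integer vectors with sum $1$, so each row is a standard basis vector. Hence $A$ is a permutation matrix. Finally, both $A(\p_+\Omega)$ and $\p_+\Omega'$ meet each ray in $\R^n_{\geq0}$ exactly once. So the inclusion is an equality, and $A\Omega=\Omega'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{isotopy}]
Let $\varphi_t$, $t\in[0,1]$, be a smooth path of symplectomorphisms of $\Int X_\Omega$ from the identity to a permutation matrix $B$. Put $S=\p_+\Omega$, and let $P=P_{n+1}$ be as above. Choose $\ep>0$ with $P\subset(2\ep,\infty)^n$. Choose $0<c<\ep/10$ so small that the only integer matrix $M$ with $\|Mp\|\leq4c$ for all $p\in P$ is zero. Let $U$ be given by Proposition \ref{matrix}.

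The set $\mu^{-1}(\Omega\setminus U)$ is a compact subset of $\Int X_\Omega$, and so is the union of its preimages under the $\varphi_t$. Hence for some $r\in(1/2,1)$ we have $\mu(\varphi_t(L_p))\subset U$ for all $t$ and all $p\in rP$. Since $\Int X_\Omega$ is contractible, $\varphi_t$ is generated by a Hamiltonian. Cutting it off gives a compactly supported Hamiltonian isotopy $\psi_t$ which agrees with $\varphi_t$ on $X_{r\Omega}$.

By Proposition \ref{matrix}(3), $A(\psi_t,p)$ has a constant value $A$ on $[0,1]\times rP$. We have $\mu(\psi_0(L_p))=\{p\}$ and $\mu(\psi_1(L_p))=\{Bp\}$. So Proposition \ref{matrix}(2) gives $\|Ap-p\|\leq2c$ and $\|Ap-Bp\|\leq2c$ for all $p\in rP$. By the choice of $c$, the matrix $A$ equals both the identity and $B$.
\end{proof}

\begin{thebibliography}{CFHW96}

\bibitem[Abo14]{Abouzaid} M.~Abouzaid, \emph{Family Floer cohomology and mirror symmetry}, Proceedings of the International Congress of Mathematicians, Seoul, 2014.

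\bibitem[AS01]{AS} M.~Akveld and D.~Salamon, \emph{Loops of Lagrangian submanifolds and pseudoholomorphic discs}, Geom. Funct. Anal. \textbf{11} (2001).

\bibitem[BG25]{BG} E.~Barut and V.~L.~Ginzburg, \emph{Barcode growth for toric-integrable Hamiltonian systems}, arXiv:2503.08922.

\bibitem[BC07]{BC} P.~Biran and O.~Cornea, \emph{Quantum structures for Lagrangian submanifolds}, arXiv:0708.4221.

\bibitem[Bou02]{Bourgeois} F.~Bourgeois, \emph{A Morse-Bott approach to contact homology}, PhD thesis, Stanford University, 2002.

\bibitem[BO09]{BO} F.~Bourgeois and A.~Oancea, \emph{Symplectic homology, autonomous Hamiltonians, and Morse-Bott moduli spaces}, Duke Math. J. \textbf{146} (2009).

\bibitem[Che96]{Ch96} Yu.~V.~Chekanov, \emph{Lagrangian tori in a symplectic vector space and global symplectomorphisms}, Math. Z. \textbf{223} (1996).

\bibitem[Che98]{Ch98} Yu.~V.~Chekanov, \emph{Lagrangian intersections, symplectic energy, and areas of holomorphic curves}, Duke Math. J. \textbf{95} (1998).

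\bibitem[CFHW96]{CFHW} K.~Cieliebak, A.~Floer, H.~Hofer and K.~Wysocki, \emph{Applications of symplectic homology II: Stability of the action spectrum}, Math. Z. \textbf{223} (1996).

\bibitem[EP06]{EP} M.~Entov and L.~Polterovich, \emph{Quasi-states and symplectic intersections}, Comment. Math. Helv. \textbf{81} (2006).

\bibitem[FHW94]{FHW} A.~Floer, H.~Hofer and K.~Wysocki, \emph{Applications of symplectic homology I}, Math. Z. \textbf{217} (1994).

\bibitem[Fra04]{Frauenfelder} U.~Frauenfelder, \emph{The Arnold-Givental conjecture and moment Floer homology}, Int. Math. Res. Not. (2004), no.~42.

\bibitem[FOOO09]{FOOO} K.~Fukaya, Y.-G.~Oh, H.~Ohta and K.~Ono, \emph{Lagrangian intersection Floer theory: anomaly and obstruction}, AMS/International Press, 2009.

\bibitem[HLL11]{HLL} S.~Hu, F.~Lalonde and R.~Leclercq, \emph{Homological Lagrangian monodromy}, Geom. Topol. \textbf{15} (2011).

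\bibitem[Hut24]{Hzeta} M.~Hutchings, \emph{Zeta functions of dynamically tame Liouville domains}, arXiv:2402.07003.

\bibitem[Hut]{Hclass} M.~Hutchings, \emph{Classification of some open toric domains}, preprint.

\bibitem[MS12]{MS} D.~McDuff and D.~Salamon, \emph{$J$-holomorphic curves and symplectic topology}, second edition, American Mathematical Society, 2012.

\bibitem[Oh97]{Oh} Y.-G.~Oh, \emph{Gromov-Floer theory and disjunction energy of compact Lagrangian embeddings}, Math. Res. Lett. \textbf{4} (1997).

\bibitem[Sch05]{Schlenk} F.~Schlenk, \emph{Embedding problems in symplectic geometry}, de Gruyter, 2005.

\bibitem[Sei97]{Se97} P.~Seidel, \emph{$\pi_1$ of symplectic automorphism groups and invertibles in quantum homology rings}, Geom. Funct. Anal. \textbf{7} (1997).

\bibitem[Sei08]{Se08} P.~Seidel, \emph{Fukaya categories and Picard-Lefschetz theory}, European Mathematical Society, 2008.

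\bibitem[Sik89]{Sikorav} J.-C.~Sikorav, \emph{Rigidit\'e symplectique dans le cotangent de $T^n$}, Duke Math. J. \textbf{59} (1989).

\bibitem[Sun78]{Sunada} T.~Sunada, \emph{Holomorphic equivalence problem for bounded Reinhardt domains}, Math. Ann. \textbf{235} (1978).

\bibitem[Ush18]{Usher} M.~Usher, \emph{Symplectic Banach-Mazur distances between subsets of $\C^n$}, arXiv:1811.00734.

\bibitem[Var21]{Varolgunes} U.~Varolgunes, \emph{Mayer-Vietoris property for relative symplectic cohomology}, Geom. Topol. \textbf{25} (2021).

\bibitem[Yao22]{Yao} Y.~Yao, \emph{From cascades to $J$-holomorphic curves and back}, arXiv:2206.04334.

\end{thebibliography}
\end{document}
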